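\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Zeros of Cosine Polynomials: A Short Proof by Simultaneous Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Sahasrabudhe's theorem that, for a finite set $A$ of non-negative integers, the function
\[ f_A(\theta)=\sum_{a\in A}\cos(a\theta) \]
has at least $(\log\log\log|A|)^{1/2-o(1)}$ zeros in $[0,2\pi]$, and of its extension to bounded integer coefficients. The proof takes about two pages and already yields Bedert's stronger bound $(\log\log|A|)^{1-o(1)}$. As in the earlier proofs, the one substantial result that we quote is the solution of Littlewood's $L_1$ conjecture. The new step finds a period for the coefficients by applying Dirichlet's approximation theorem to the sign changes. With one further page we raise the lower bound to $(\log|A|)^{1/8-o(1)}$.
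\end{abstract}

\section{Introduction}

By a \emph{cosine polynomial} we mean a function
\[ f(\theta)=\sum_{r=0}^{n}C_r\cos(r\theta) \]
with real coefficients $C_r$. Such a function need not vanish anywhere, however many terms it has. The situation changes when the coefficients are restricted. In Problem 22 of his 1968 book \cite{Lit}, Littlewood asked how few zeros $f_A(\theta)=\sum_{a\in A}\cos(a\theta)$ can have in a period when $A$ is a set of $N$ non-negative integers, and he suggested that the answer is close to $N$. Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL} refuted this with examples having $O(N^{5/6}\log N)$ zeros. Ju\v{s}kevi\v{c}ius and Sahasrabudhe \cite{JS} and Konyagin \cite{Kon2} later lowered the count to $O((N\log N)^{2/3})$.

That the number of zeros tends to infinity with $N$ was conjectured in \cite{BEFL} and proved independently by Erd\'elyi \cite{Erd1} and Sahasrabudhe \cite{Sah}. Sahasrabudhe obtained the explicit bound $(\log\log\log N)^{1/2-o(1)}$. Erd\'elyi \cite{Erd2} then simplified that argument and raised the exponent to $1-o(1)$. Bedert \cite{Bed1}, building on lemmas from both \cite{Sah} and \cite{Erd2}, reached $(\log\log N)^{1-o(1)}$, which is the best previous bound that we know of.

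\subsection{Main results}

Our first aim is a short proof of these lower bounds. We always count \emph{sign changes} on $\R/2\pi\Z$, so in particular the zeros that we find are distinct. The letters $c,C$ denote positive absolute constants.

\begin{theorem}\label{thm:main}
If $A$ is a sufficiently large finite set of non-negative integers, then $f_A$ has at least $c\log\log|A|/\log\log\log|A|$ sign changes.
\end{theorem}

As in \cite{Sah}, this is a case of a result on integer coefficients, in which $|f(0)|$ takes the place of $|A|$.

\begin{theorem}\label{thm:general}
Let $M\ge1$ and $k\ge2$ be integers. If $f$ is a cosine polynomial with integer coefficients $C_r\in[-M,M]$ and at most $k$ sign changes, then
\[ |f(0)|\le\exp\big((Mk)^{Ck}\big). \]
Consequently, any cosine polynomial with such coefficients and with $\log\log|f(0)|\ge3$ has at least
\[ \frac{c\,\log\log|f(0)|}{\log M+\log\log\log|f(0)|}-2 \]
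sign changes.
\end{theorem}

For any fixed finite set of integer coefficients and $|f(0)|$ large, these bounds contain Theorems 1 and 2 of \cite{Sah}, together with their improvements in \cite{Erd2,Bed1}. The method also gives an exponentially better bound for Littlewood's problem, which appears to be new.

\begin{theorem}\label{thm:log}
Under the hypotheses of Theorem~\ref{thm:general},
\[ |f(0)|\le\exp\big(CM^4k^8\log^4(Mk)\big). \]
In particular, if $|A|$ is large then $f_A$ has at least $c(\log|A|)^{1/8}(\log\log|A|)^{-1/2}$ sign changes.
\end{theorem}

\subsection{A structure theorem for polynomials with few sign changes}

We keep the two-step plan of \cite{Erd1,Sah}. First, few sign changes force the coefficients to be periodic apart from a few breaks. Second, a polynomial of this shape with $|f(0)|$ large changes sign often. Most of the work in the earlier proofs lies in the first step, which for us is the following statement.

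\begin{theorem}\label{thm:structure}
Let $M\ge1$ and $k\ge2$ be integers. Let $f$ be a non-zero, real-valued exponential polynomial with at most $k$ sign changes, whose Fourier coefficients are Gaussian integers of modulus at most $M$. Then there is a positive integer $D\le(CMk)^k$ such that
\[ \log\big|\{n\in\Z:\hat f(n)\ne\hat f(n-D)\}\big|\le CMk^2\log(Mk). \]
\end{theorem}

Cutting $\Z$ just before each exceptional $n$ leaves intervals on which $\hat f$ has period $D$. Applied to $2f$, the theorem therefore also recovers the structure theorem for mixed sine and cosine sums \cite[Theorem 4]{Sah}. For fixed $M$ the number of intervals is now $\exp(k^{2+o(1)})$, whereas the bounds in \cite{Sah,Erd2,Bed1} are at least doubly exponential in $k$.

Those papers multiply $f$ by a \emph{companion polynomial} $P$, chosen so that $Pf\ge0$. This controls the $L_1$ norm, but the coefficients of $Pf$ are no longer integers and can be tiny without vanishing. Dealing with the tiny coefficients requires ranks of windows of coefficients, Cramer's rule, linear recurrences, cyclotomic polynomials and estimates for Euler's function.

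We multiply instead by $|1-e^{iD\theta}|^2$, where $D$ is chosen by the pigeonhole principle so that this factor nearly vanishes at every sign change. The coefficients remain integers, so none of those tools is needed. If $K$ is the number of exceptional $n$, then the $L_1$ norm of the product is at least about $\log K$ by the solution of Littlewood's $L_1$ conjecture. Pairing the product with the sign of $f$ shows that the same norm is at most a small multiple of $\log K$, plus a term depending only on $k$ and $M$. Hence $K$ is bounded.

\subsection{Organization and notes}

Section~\ref{sec:prelim} fixes notation and states the two results that we quote. The two steps are carried out in Sections~\ref{sec:reduction} and \ref{sec:structured}, and Section~\ref{sec:proofs} combines them to prove Theorems~\ref{thm:main} and \ref{thm:general}. Section~\ref{sec:log} is needed only for Theorem~\ref{thm:log}. We neither use nor reprove the auxiliary theorem of \cite{Sah} on correlation with low-degree polynomials.

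The main new ingredient is Lemma~\ref{lem:upper}, along with its use in Theorem~\ref{thm:structure}. Several other ideas are borrowed. Measuring structure by the number of terms of $(1-e^{iD\theta})f$ follows Erd\'elyi. The telescoping in Lemma~\ref{lem:twice} occurs in the proof of \cite[Lemma 3.7]{Erd2} and has a counterpart in \cite{Sah}. Turning an almost-period of an integer sequence into a period is in the spirit of Helson's work on idempotent measures \cite{Hel}. Section~\ref{sec:structured} is a shortened form of Bedert's refinement \cite[Section 3]{Bed1} of Sahasrabudhe's averaging argument. In particular, the non-negative averaging kernel and the logarithm in Lemma~\ref{lem:steps} are due to Bedert. The sources for Section~\ref{sec:log} are given there.

\section{Preliminaries}\label{sec:prelim}

We write $z=e^{i\theta}$. Logarithms are natural, and $X\ll Y$ means $X\le CY$. Norms, inner products and Fourier coefficients are taken with respect to $d\theta/2\pi$ on $\R/2\pi\Z$. An \emph{exponential polynomial} is a finite sum $g=\sum_{n\in\Z}\hat g(n)z^n$, and $\nu(g)$ denotes its number of non-zero coefficients.

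Littlewood's $L_1$ conjecture was proved by Konyagin \cite{Kon1} and by McGehee, Pigno and Smith \cite{MPS}. We use it in the following form, which is in \cite{MPS}. The weighted version used in \cite{Sah,Erd2} is not needed.

\begin{theorem}\label{thm:L1}
There is an absolute constant $C_0$ such that $\log\nu(g)\le C_0\|g\|_1$ for every exponential polynomial $g\ne0$ whose non-zero coefficients have modulus at least $1$.
\end{theorem}

We take $C_0$ to be a positive integer. We also use Dirichlet's approximation theorem: given at most $k$ real numbers $\theta_j$ and a positive integer $Q$, there is an integer $1\le D\le Q^k$ such that every $D\theta_j/2\pi$ is within $1/Q$ of an integer. In particular,
\begin{equation}\label{eq:dirichlet}
|1-e^{iD\theta_j}|\le 2\pi/Q\qquad\text{for all }j.
\end{equation}

\section{Reduction to Periodic Coefficients}\label{sec:reduction}

Throughout this section $f$ is as in Theorem~\ref{thm:structure}. For a positive integer $D$, put
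\begin{equation}\label{eq:hg}
h=(1-z^D)f,\qquad g=(1-z^{-D})h=|1-z^D|^2f,\qquad K=\nu(h).
\end{equation}
Then $\hat h(n)=\hat f(n)-\hat f(n-D)$ and $\hat g(n)=\hat h(n)-\hat h(n+D)$. Both polynomials are non-zero and have Gaussian integer coefficients, and $K$ is the number that we must bound. We first observe that $g$ has nearly as many terms as $h$.

\begin{lemma}\label{lem:twice}
If $\hat h(n)\ne0$, then $\hat g(n+jD)\ne0$ for some integer $0\le j<2M$. Hence $K\le2M\nu(g)$.
\end{lemma}

\begin{proof}
Otherwise $\hat h(n)=\hat h(n+D)=\dots=\hat h(n+2MD)$. Adding these terms gives
\[ (2M+1)\hat h(n)=\hat f(n+2MD)-\hat f(n-D). \]
The left side has modulus at least $2M+1$ and the right side at most $2M$, a contradiction.
\end{proof}

The next lemma shows that a good choice of $D$ makes $\|g\|_1$ small.

\begin{lemma}\label{lem:upper}
If \eqref{eq:dirichlet} holds at every sign change $\theta_j$ of $f$, then
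\[ \|g\|_1\le\frac{8Mk}{Q}\log K+8Mk(3+\log D). \]
\end{lemma}

\begin{proof}
Let $s$ be the sign of $f$, regarded as a $\pm1$-valued step function that jumps at the points $\theta_j$. Since $|g|=gs$, Parseval's formula gives
\begin{equation}\label{eq:pair}
\|g\|_1=\langle g,s\rangle=\langle h,(1-z^D)s\rangle\le2M\sum_{n:\,\hat h(n)\ne0}|\hat s(n)-\hat s(n-D)|.
\end{equation}
If the jump at $\theta_j$ is $2\varepsilon_j$, where $\varepsilon_j=\pm1$, then integration by parts shows that
\[ n\hat s(n)=\frac1{\pi i}\sum_j\varepsilon_je^{-in\theta_j}. \]
Thus $|n\hat s(n)|\le k$, and \eqref{eq:dirichlet} gives $|n\hat s(n)-(n-D)\hat s(n-D)|\le2k/Q$. For $n\ne0,D$ we deduce that
\[ |\hat s(n)-\hat s(n-D)|\le\frac{2k}{Q|n|}+\frac{D|\hat s(n-D)|}{|n|}\le\frac{2k}{Q|n|}+k\left|\frac1{n-D}-\frac1n\right|. \]
The sum of $1/|n|$ over at most $K$ distinct non-zero integers is at most $2(1+\log K)$. The sum of $|1/(n-D)-1/n|$ over all $n\ne0,D$ is at most $4(1+\log D)$, because each of the ranges $n<0$ and $n>D$ telescopes to $\sum_{r=1}^D1/r$, and the range $0<n<D$ contributes $2\sum_{r=1}^{D-1}1/r$. Finally, the terms $n=0,D$ in the sum in \eqref{eq:pair} are each at most $2$. Therefore
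\[ \|g\|_1\le2M\Big(\frac{4k}{Q}(1+\log K)+4k(1+\log D)+4\Big), \]
which implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Put $Q=16C_0Mk$, and choose $D\le Q^k$ so that \eqref{eq:dirichlet} holds at the sign changes of $f$. Applying Lemma~\ref{lem:twice}, Theorem~\ref{thm:L1} and Lemma~\ref{lem:upper} in turn, we obtain
\[ \log\frac{K}{2M}\le\log\nu(g)\le C_0\|g\|_1\le\frac12\log K+8C_0Mk(3+\log D). \]
Since $K$ is finite, we may subtract $\frac12\log K$ from both ends. As $\log D\ll k\log(Mk)$, this gives $\log K\ll Mk^2\log(Mk)$.
\end{proof}

For use in Section~\ref{sec:log}, we note that the same chain of inequalities now shows that
\begin{equation}\label{eq:gnorm}
\|g\|_1\ll Mk^2\log(Mk).
\end{equation}

\section{The Periodic Case}\label{sec:structured}

Say that an exponential polynomial $G$ has \emph{at most $L$ steps} if the support of $\hat G$ can be partitioned into at most $L$ intervals of integers, on each of which $\hat G$ is constant. Summing over a period turns periodic coefficients into steps.

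\begin{lemma}\label{lem:average}
Let $f\ne0$ be a cosine polynomial whose Fourier coefficients are integers in $[-M,M]$. Let $D,h,K$ be as in \eqref{eq:hg}, and put $G=|1+z+\dots+z^{D-1}|^2f$. Then $G$ is a cosine polynomial with the same sign changes as $f$, and
\begin{enumerate}
\item the Fourier coefficients of $G$ are integers of modulus at most $MD^2$;
\item $\nu(G)\ge|f(0)|/M$;
\item $G$ has at most $KD$ steps.
\end{enumerate}
\end{lemma}

\begin{proof}
The multiplier is even and non-negative, and its coefficients are non-negative integers with sum $D^2$. This proves the opening assertion and the first item. The second item follows because $\sum_n\hat G(n)=G(0)=D^2f(0)$. For the third, the identity $(1-z)G=(1+z^{-1}+\dots+z^{-(D-1)})h$ says that
\begin{equation}\label{eq:jumps}
\hat G(n)-\hat G(n-1)=\hat h(n)+\hat h(n+1)+\dots+\hat h(n+D-1).
\end{equation}
The right side is non-zero for at most $KD$ values of $n$.
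\end{proof}

A polynomial with few steps and few sign changes has small $L_1$ norm.

\begin{lemma}\label{lem:steps}
Let $G\ne0$ be a cosine polynomial with at most $L$ steps and at most $k$ sign changes. If $|\hat G(n)|\le W$ for all $n$, then $\|G\|_1\ll(k+1)W\log(2L)$.
\end{lemma}

\begin{proof}
The sign changes cut $[0,\pi]$ into at most $k+1$ intervals, on each of which $\int|G|=|\int G|$. As $G$ is even, it is enough to show that
\[ \int_0^xG(\theta)\,d\theta=\hat G(0)x+2\sum_{n\ge1}\hat G(n)\frac{\sin nx}{n} \]
is $O(W\log(2L))$ for $0<x\le\pi$. The terms of the sum with $n\le L/x$ contribute at most
\[ W\sum_{1\le n\le L/x}\min(x,1/n)\le W(2+\log L). \]
The remaining terms fall into at most $L$ intervals $[a,b]$, with $a>L/x$, on which $\hat G$ is constant. By Abel summation,
\[ \left|\sum_{n=a}^b\frac{\sin nx}{n}\right|\le\frac1{a\sin(x/2)}\le\frac{\pi}{ax}\le\frac\pi L, \]
so together these intervals contribute at most $\pi W$.
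\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:general}}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:general}]
Let $f$ be as in Theorem~\ref{thm:general}; we may assume that $f(0)\ne0$. After replacing $f$ by $2f$ and $M$ by $2M$, which affects only the constant $C$, the Fourier coefficients of $f$ are integers in $[-M,M]$. Theorem~\ref{thm:structure} provides $D\le(CMk)^k$ with $\log K\ll Mk^2\log(Mk)$. Let $G$ be as in Lemma~\ref{lem:average}. By Theorem~\ref{thm:L1} and Lemma~\ref{lem:steps},
\[ \log\frac{|f(0)|}{M}\le\log\nu(G)\le C_0\|G\|_1\ll kMD^2\log(2KD)\le(Mk)^{O(k)}. \]
This proves the first assertion of Theorem~\ref{thm:general}.

For the second, let $k$ be two more than the number of sign changes, and put $Y=\log\log|f(0)|\ge3$. We have shown that $Y\le Ck\log(Mk)$. So either $k\ge Y$ or $k\ge Y/(C\log(MY))$, and in both cases $k\ge cY/\log(MY)$, as required. Theorem~\ref{thm:main} follows on taking $M=1$, since $f_A(0)=|A|$.
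\end{proof}

\section{Proof of Theorem~\ref{thm:log}}\label{sec:log}

The argument above loses a factor $D^2$, which is exponential in $k$. To avoid this loss we look for sign changes near $\theta=0$, one scale at a time. We shall see that each scale contains either a sign change of $f$ or a frequency of $g$, and that \eqref{eq:gnorm} allows only a few scales of the second kind.

The latter fact is a standard dual form of the moment inequality for lacunary series, which goes back to Zygmund and Rudin \cite{Rud}. A more general version is in \cite[Section 5]{Bed3}. We include the proof.

\begin{lemma}\label{lem:lacunary}
Let $p$ be a positive integer, and let $g\ne0$ be an exponential polynomial with integer coefficients and $\|g\|_\infty\le e^p$. If $\hat g$ is non-zero at positive integers $n_1,\dots,n_r$ with $n_{j+1}>pn_j$ for all $j<r$, then $r\le ep\|g\|_1^2$.
\end{lemma}

\begin{proof}
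Let $v=\sum_j\operatorname{sgn}(\hat g(n_j))z^{n_j}$. Two sums of $p$ of the $n_j$, with repetition allowed, are equal only if they have the same terms. Indeed, after cancelling common terms, the largest remaining term would exceed the whole of the other side. Hence $\|v\|_{2p}^{2p}\le p!\,r^p\le(pr)^p$. By H\"older's inequality and the bound $\|g\|_1\ge1$,
\[ r\le\langle g,v\rangle\le\|g\|_1^{1-1/(2p)}\|g\|_\infty^{1/(2p)}\|v\|_{2p}\le\|g\|_1\sqrt{epr}.\qedhere \]
\end{proof}

From now on $f,M,D,G$ are as in the first paragraph of Section~\ref{sec:proofs}, and $h,g,K$ are as in \eqref{eq:hg}. Put
\[ H=2MKD,\qquad T=25H^2. \]
The next lemma uses the familiar principle that a bounded function with small mean and large mean square must change sign. See \cite{Bed2} for a use of this principle in a related problem.

\begin{lemma}\label{lem:scale}
Let $u$ be an integer with $T\le u\le|f(0)|/H$. Then either $f$ changes sign in $J=\big(1/(uT),\,T/u\big)$, or $\hat g(n)\ne0$ for some $n\in[u/T^2,\,2uT^2]$.
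\end{lemma}

\begin{proof}
Put $c_n=\hat G(n-1)-\hat G(n)$. Then $G=\sum_{n\ge1}c_n\sum_{|r|<n}z^r$, so
\[ S(\theta):=G(\theta)\sin(\theta/2)=\sum_{n\ge1}c_n\sin\big((n-\tfrac12)\theta\big). \]
By \eqref{eq:jumps} we have $|S|\le\sum_{n\ge1}|c_n|\le H$.

By Lemma~\ref{lem:average}, $\hat G$ is non-zero on some run of at least $|f(0)|/(MKD)\ge u$ consecutive integers. Its support therefore meets every residue class modulo $u$. At the least element of the support in each class, $(1-z^u)G$ has a non-zero integer coefficient. Thus
\[ u\le\|(1-z^u)G\|_2^2=\frac4\pi\int_0^\pi\frac{\sin^2(u\theta/2)}{\sin^2(\theta/2)}S(\theta)^2\,d\theta\le\frac4\pi\int_0^\pi\min(u,\pi/\theta)^2S(\theta)^2\,d\theta. \]
The parts of the last integral to the left and right of $J$ are at most $H^2u/T$ and $\pi^2H^2u/T$. On $J$ the integrand is at most $\pi uH|S(\theta)|/\theta$. Dividing by $u$, we obtain
\begin{equation}\label{eq:mass}
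1\le\frac{14H^2}{T}+4H\int_J\frac{|S(\theta)|}{\theta}\,d\theta.
\end{equation}

Suppose that both alternatives fail. If $n\ge1$ and $c_n\ne0$, then \eqref{eq:jumps} and Lemma~\ref{lem:twice} show that $\hat g$ is non-zero somewhere in $[n,n+2MD]$. Since $2MD\le T$, this forces $n<u/T^2$ or $n\ge uT^2+1$. In either case
\[ \left|\int_J\frac{\sin((n-\frac12)\theta)}{\theta}\,d\theta\right|\le\frac2T. \]
In the first case this follows from $|\sin x|\le|x|$. In the second it follows from the bound $|\int_a^b\theta^{-1}\sin(\lambda\theta)\,d\theta|\le2/(\lambda a)$ for $0<a<b$ and $\lambda>0$, which comes from integrating by parts. As $S$ does not change sign in $J$, we conclude that
\[ \int_J\frac{|S(\theta)|}{\theta}\,d\theta=\left|\int_J\frac{S(\theta)}{\theta}\,d\theta\right|\le\frac{2H}{T}. \]
Now \eqref{eq:mass} gives $1\le22H^2/T=22/25$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
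Put $B=Mk^2\log(Mk)$ and $p=\lceil\log T\rceil$. Theorem~\ref{thm:structure} and \eqref{eq:gnorm} give $p\ll B$ and $\|g\|_1\ll B$. We also have $\|g\|_\infty\le4MK\le T\le e^p$ and $p<T/2$.

Let $m$ be the number of integers $j\ge1$ with $T^{5j}\le|f(0)|/H$, so that $|f(0)|\le T^{5m+6}$. Apply Lemma~\ref{lem:scale} with $u=T^{5j}$ for $j=1,\dots,m$. The intervals $J$ are disjoint, so the first alternative holds for at most $k$ values of $j$. Every other $j$ gives a frequency of $g$ in $[T^{5j-2},2T^{5j+2}]$, and each of these frequencies is at least $T/2>p$ times the one before. By Lemma~\ref{lem:lacunary},
\[ m\le k+ep\|g\|_1^2\ll B^3. \]
Hence $\log|f(0)|\le(5m+6)p\ll B^4$, which is the first assertion. For $f_A$ it reads $\log|A|\ll k^8\log^4k$, and the second assertion follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bed1} B. Bedert, \emph{An improved lower bound for a problem of Littlewood on the zeros of cosine polynomials}, arXiv:2407.16075.

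\bibitem{Bed2} B. Bedert, \emph{On the zeros of reciprocal Littlewood polynomials}, arXiv:2312.04454.

\bibitem{Bed3} B. Bedert, \emph{Large sum-free subsets of sets of integers via $L^1$-estimates for trigonometric series}, arXiv:2502.08624.

\bibitem{BEFL} P. Borwein, T. Erd\'elyi, R. Ferguson and R. Lockhart, \emph{On the zeros of cosine polynomials: solution to a problem of Littlewood}, Ann. of Math. \textbf{167} (2008), 1109--1117.

\bibitem{Erd1} T. Erd\'elyi, \emph{The number of unimodular zeros of self-reciprocal polynomials with coefficients in a finite set}, Acta Arith. \textbf{176} (2016), 177--200.

\bibitem{Erd2} T. Erd\'elyi, \emph{Improved lower bound for the number of unimodular zeros of self-reciprocal polynomials with coefficients in a finite set}, arXiv:1702.05823.

\bibitem{Hel} H. Helson, \emph{Note on harmonic functions}, Proc. Amer. Math. Soc. \textbf{4} (1953), 686--691.

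\bibitem{JS} T. Ju\v{s}kevi\v{c}ius and J. Sahasrabudhe, \emph{Cosine polynomials with few zeros}, Bull. London Math. Soc. \textbf{53} (2021), 877--892.

\bibitem{Kon1} S. V. Konyagin, \emph{On a problem of Littlewood}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 243--265.

\bibitem{Kon2} S. V. Konyagin, \emph{On zeros of sums of cosines}, Math. Notes \textbf{108} (2020), 538--541.

\bibitem{Lit} J. E. Littlewood, \emph{Some Problems in Real and Complex Analysis}, Heath, Lexington, Massachusetts, 1968.

\bibitem{MPS} O. C. McGehee, L. Pigno and B. Smith, \emph{Hardy's inequality and the $L^1$ norm of exponential sums}, Ann. of Math. \textbf{113} (1981), 613--618.

\bibitem{Rud} W. Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. \textbf{9} (1960), 203--227.

\bibitem{Sah} J. Sahasrabudhe, \emph{Counting zeros of cosine polynomials: on a problem of Littlewood}, Adv. Math. \textbf{343} (2019), 495--521; arXiv:1610.07680.

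\end{thebibliography}

\end{document}
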